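\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ai}{\operatorname{Ai}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}

\begin{document}

\title[Non-convex analytic plane domains]{Spectral determination of non-convex analytic plane domains up to five parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet inverse spectral problem in an explicit, $C^2$-open class $\D$ of non-convex real analytic plane domains. We assume no symmetry and no condition on periodic billiard orbits. We prove that every $\Omega\in\D$ is determined in $\D$ by its spectrum and five real numbers, and that outside countably many finite-dimensional families the spectrum alone suffices.
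\end{abstract}

\maketitle

\section{Introduction}

This paper reduces the inverse spectral problem to finitely many parameters for the class $\D$ of bounded, simply connected plane domains $\Omega$ such that:
$$\left\{\begin{array}{ll}
\text{(i)} & \pa\Omega \text{ is real analytic and } \Omega \text{ is not convex;}\\
\text{(ii)} & \text{every arc of } \pa\Omega \text{ has total signed curvature } >-\pi/2;\\
\text{(iii)} & \text{each support line touches } \pa\Omega \text{ in at most two points,}\\
 & \text{and the curvature is positive there.}
\end{array}\right.$$
The boundary of the convex hull consists of $m\ge1$ arcs of $\pa\Omega$ and $m$ bitangent segments, which we call \emph{lids}. Given a lid $AB$, traverse the hull in the direction from $A$ to $B$. Let $R_A(\ph)$, $R_B(\ph)$ be the radius of curvature of $\pa\Omega$ near $A$ and $B$, as functions of the angle through which the tangent has turned from the lid. \emph{Isospectral} refers to the Dirichlet eigenvalues with multiplicity.

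\begin{theo}\label{FIVE}
In any set of mutually isospectral domains in $\D$, one can mark an oriented lid $AB$ of each member so that
$$\Omega\longmapsto\big(|AB|,\ R_A(0),\ R_A'(0),\ R_A'''(0),\ R_B'(0)\big)\in\R^5$$
is one-to-one on congruence classes. In particular, no continuous isospectral family of pairwise non-congruent domains in $\D$ has more than five parameters.
\end{theo}

\begin{theo}\label{DET}
There are countably many finite-dimensional families of domains such that, if $\Omega\in\D$ belongs to none of them, every $\tilde\Omega\in\D$ isospectral to $\Omega$ is congruent to $\Omega$.
\end{theo}

We comment on the hypotheses. Condition (ii) says that the boundary never turns backwards through a right angle. Condition (iii) says that the convex hull is non-degenerate. Both are $C^2$-open and can be checked on a given curve. For example, $\D$ contains $\{\varrho<1+\frac15\cos3\theta\}$ and all its analytic $C^2$-small perturbations. Continuity in Theorem \ref{FIVE} refers to the $C^\infty$ topology.

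A \emph{finite-dimensional family} is given by an algebraic variety $V$ over $\Q$ and a sequence of rational functions $\rho_k\in\Q(V)$. It consists of the domains for which $(R_A/2)^{1/3}=\sum\rho_k(v)\ph^k$ for some lid and some $v\in V$. By analyticity, $v$ determines the domain.

The spectrum does not determine every polygon \cite{GWW}, and it is a basic question whether it determines every analytic domain. Zelditch \cite{Z.1} proved that it does within a generic class with two mirror symmetries. He showed that the normal form at a bouncing ball orbit is a spectral invariant and applied a theorem of Colin de Verdi\`ere \cite{CV}. He later treated a single mirror symmetry reversing the orbit \cite{Z.2}, and Hezari and Zelditch treated central symmetry \cite{HZ.2}. In each case the symmetry identifies the two boundary germs seen by the orbit, and the orbit must satisfy generic dynamical conditions.

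Near the disc, ellipses are spectrally determined \cite{HZ.1}, and mirror symmetric domains are rigid in their class \cite{DKW}. Zhou \cite{Zh} has shown that analyticity is audible among strictly convex domains. For arbitrary smooth domains, isospectral sets are compact \cite{OPS}. Theorem \ref{FIVE} replaces compactness by a dimension bound, valid at every point of an explicit open class.

Our invariants come from a geodesic of the \emph{exterior}, namely the boundary of the convex hull. At a lid we again meet two unknown germs. But the invariant attached to a lid is a function of two variables, and this takes the place of the symmetry.

\subsection{Outline of the proof}

\subsubsection{Passing to the exterior}
The spectrum, indeed already the sequence of heat invariants, determines for small times a wave trace on the universal cover of the exterior. By (ii) this trace is analytic for $t>0$, so it is determined for all times (\S3). The use of the cover goes back at least to Friedlander \cite{F}. We rely on Sj\"ostrand's propagation theorem \cite{S}, which was applied to exterior wave traces in \cite{BLR}. Related ideas are the resurgence of the Weyl series \cite{BH} and inside--outside duality \cite{EP}.

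\subsubsection{Recovering the monodromy}
The trace on the cover is an average over Aharonov--Bohm fluxes. Its low energy expansion allows us to undo the average. We obtain the eigenvalues of the operator which carries a solution of $(\Delta+\ka^2)u=0$ once around $\Omega$ (\S4).

\subsubsection{Creeping waves}
As $\ka\to+\infty$ the eigenfunctions creep along the hull and jump across the lids. The product of the first $n$ eigenvalues contains one determinant $\det\K(a_i,a_j)_{i,j\le n}$ for each lid, where the $-a_i$ are the zeros of the Airy function (\S5). The creeping waves themselves are classical \cite{Lu}, \cite{BB}.

\subsubsection{Spectral invariance of the lid function}
The power sums of $a_1,\dots,a_n$ are algebraically independent functions of $n$. We may therefore replace the Airy zeros by free variables, separate the lids, and read off the phase $L(I,J)$ of one kernel $\K$ (\S6).

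\subsubsection{Conclusion of the proof}
The germs at $A$ and $B$ enter $L$ along different edges of its Newton polygon. Both theorems follow from this (\S7).

\subsection{Future problems}
We do not prove that the spectrum is one-to-one on all of $\D$, although we know no non-congruent isospectral pair in it. It would suffice to show that the overdetermined formal equation $L^\circ=\tilde L^\circ$ of \S7 has only trivial convergent solutions. Our comparison domains must lie in $\D$. The method gives no determination result for convex domains, which have no lid.

\section{Preliminaries}

\subsection{Notation}
We take $\Delta\ge0$, $\la=\ka^2$ and $e(\ph)=(\cos\ph,\sin\ph)$. The boundary is parametrized counterclockwise by $\gamma$, its outward normal is $\mathbf n$, and $h=x\cdot\mathbf n$. Let $X$ be the universal cover of $\R^2\setminus\Omega$, with deck transformation $\tau$. Throughout, $\Omega,\tilde\Omega\in\D$ are isospectral, and a tilde marks the objects attached to $\tilde\Omega$. After translations and a common dilation, both contain $0$ and have closure in the open unit disc.

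\subsection{Analytic rays}
We need the following properties of Sj\"ostrand's \emph{analytic rays} in $X$. They have unit speed, are straight in the interior, and reflect in the usual way at transversal hits. Their direction is continuous at times of tangency. They may follow the boundary, whatever its curvature, and leave it tangentially at any time.

\begin{theo}[\cite{S}]\label{SJ}
Let $u$ be an extendible distribution solving the wave equation on $\R\times X$, whose boundary values vanish off a closed set $S$. Away from $S$, the boundary analytic wave front set of $u$ is a union of maximally extended analytic rays. Off its projection, $u$ is analytic up to the boundary.
\end{theo}

\begin{lem}\label{LOOP}
Given $t_0>0$, no analytic ray of length $\ge t_0$ has both ends in a sufficiently short interval of $\pa X$.
\end{lem}

\begin{proof}
Let $\vartheta(s)$ be the angle of $\mathbf n$ at arclength $s$. By (ii), shifting and smoothing $\max_{s'\le s}\vartheta(s')$ gives a function $\mu$ with $\mu'>0$, $\mu-\vartheta$ periodic and $|\mu-\vartheta|\le b<\pi/4$. The map $(s,\varrho)\mapsto\gamma(s)+\varrho e(\mu(s))$, $\varrho\ge0$, has Jacobian $\cos(\vartheta-\mu)+\varrho\mu'>0$. By a degree count it gives global coordinates on $X$.

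Consider a ray with both ends on $\pa X$, and let $\beta$ be the angle from $e(\mu)$ to its direction. On straight parts $\cos\beta$ is non-decreasing, because $\mu'>0$. At reflections it increases. We have $\cos\beta\ge-\sin b$ at the start, $\cos\beta\le\sin b$ at the end, and both inequalities at tangencies. Hence $|\cos\beta|\le\sin b$ throughout.

A reflection changes the direction by a multiple of $\mathbf n$, so it changes $\sin\beta$ by at most $2\sin b\tan b<2\cos b$. Thus $\sin\beta$ keeps its sign. So $s$ is monotone along the ray, with speed bounded below during the first $t_0$ units of time.
\end{proof}

\section{Passing to the exterior}

Let $\Lambda^{in},\Lambda^{ex},\Lambda^X$ be the positive Dirichlet-to-Neumann operators of $\Delta+\la$ on $\Omega$, on $\R^2\setminus\Omega$ and on $X$. In terms of the Poisson operator $P$ and the Dirichlet resolvent $G$, we have $\pa_\la\Lambda=P^tP$ and $\pa_\la^2\Lambda=-2P^tGP$. The last operator has a continuous kernel, polynomially bounded in $\Re\ka\ge1$. In each case put
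$$W(\la)=\int_0^{|\pa\Omega|}h(s)\,\pa_\la^2\Lambda(s,s)\,ds.$$
Rellich's identity $\int h|\pa_{\mathbf n}u_j|^2=2\la_j$ gives $W^{in}=-4\sum\la_j(\la_j+\la)^{-3}$. Hence $W^{in}=\tilde W^{in}$.

\begin{lem}\label{EXP}
There is $c>0$ such that $W^X-\tilde W^X=O(e^{-c\ka})$ as $\ka\to+\infty$.
\end{lem}

\begin{proof}
The kernel of $\Lambda^{ex}$ is the sum of the deck translates of that of $\Lambda^X$, so $W^X-W^{ex}=O(e^{-c\ka})$.

Let $S$ and $D$ be the single and double layer operators. Their kernels are $K_0(\ka d)/2\pi$ and $a(s,s')\,\ka dK_1(\ka d)$, where $d=|\gamma(s)-\gamma(s')|$ and $a$ is analytic. Put $T=-\pa_sS\pa_s+\la\,\mathbf n\cdot S\mathbf n$. The Calder\'on identities give $\Lambda^{in}=T(\frac12-D)^{-1}$ and $\Lambda^{ex}=T(\frac12+D)^{-1}$. Since $\|D\|=O(\ka^{-1})$,
$$W^{in}=W_0+W_1,\qquad W^{ex}=W_0-W_1,\qquad W_p=\sum_{j\equiv p\ (2)}2^{j+1}\Tr h\,\pa_\la^2(TD^j).$$

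The term $j=0$ is a constant times $\ka^{-2}$. For $j\ge1$, move the derivatives $\pa_s$ off $S$ and write the trace as an integral over $s_0,\dots,s_j$. Put $\omega=\ka^{-1}$, $x_i=\ka(s_{i+1}-s_i)$ cyclically, and $|x|=\sum|x_i|$. For a small fixed $\delta$, the regions $\omega|x|\ge\delta$ contribute $O(e^{-c\ka})$ in total.

In the remaining region $\ka d=|x_i|\,q(s_i,s_{i+1})$, with $q$ analytic and equal to $1$ on the diagonal. The integrand in the variables $(s_0,x)$ therefore has the form $\omega^{j+2}g_j(\omega,s_0,x)$, where:
\begin{itemize}
\item $g_j$ is invariant under $(\omega,x)\mapsto(-\omega,-x)$;
\item $g_j$ is holomorphic in $|\omega|(1+|x|)\le4\delta$, and is bounded there by $C^{j+1}\prod(1+|\log|x_i||)e^{-|x_i|/2}$.
\end{itemize}
Expand in $\omega$, use Cauchy's estimates and $(1+|x|)^ne^{-|x|/4}\le C^nn!$, and sum over $j$. We obtain
$$\Big|W_p-\sum_{i<n,\ i\equiv p\ (2)}w_i\ka^{-i}\Big|\le C^{n+1}n!\,\ka^{-n}\qquad\text{for all }n.$$
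The $w_i$ are the coefficients of $W^{in}$, so $w_i=\tilde w_i$. Now choose $n\approx\ka/C$.
\end{proof}

\begin{prop}\label{WX}
$W^X=\tilde W^X$.
\end{prop}

\begin{proof}
The kernel of $\Lambda^X$ is the Laplace transform of the kernel $\mathcal N(t,s,s')$ of the forward Dirichlet-to-Neumann map for the wave equation. So $4\ka^3W^X$ is the Laplace transform of
$$w(t)=\int_0^{|\pa\Omega|}h(s)\,[(\pa_tt^2+t)\mathcal N](t,s,s)\,ds.$$

Fix $0<t_0<t_1$ and a closed interval $J$ as in Lemma \ref{LOOP}. For a finite measure $\mu$ on $J$, let $u$ be the forward solution with boundary values $\delta(t)\mu$. Since $u=0$ for $t<0$, every ray in its wave front set issues from $\{0\}\times J$. By Theorem \ref{SJ} and Lemma \ref{LOOP}, $u$ is analytic near $[t_0,t_1]\times J$.

The space of measures on $J$ is thus the union of the closed, convex, symmetric sets
$$\{\mu:\ |\pa_t^k\pa_{\mathbf n}u|\le C^{k+1}k!\ \text{ on }(t_0,t_1)\times J\text{ for all }k\},\qquad C=1,2,\dots$$
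By Baire's theorem one of them contains a ball about $0$. Taking point masses, we see that $\mathcal N$ is analytic in $t$, uniformly for $s,s'\in J$. Hence $w$ is analytic on $(0,\infty)$.

By Lemma \ref{EXP} and the Phragm\'en--Lindel\"of theorem, $e^{c\ka}(W^X-\tilde W^X)$ is polynomially bounded in $\Re\ka\ge1$. So $w-\tilde w$ vanishes for $t<c$, and by analyticity it vanishes everywhere.
\end{proof}

\section{Recovering the monodromy}

\subsection{A relative determinant}
For real $\al$, let $G_\al$ be the Dirichlet resolvent on functions on $X$ with $u\circ\tau=e^{2\pi i\al}u$, extended by zero to $\Omega$. Let $\A$ be the region between $\pa\Omega$ and the unit circle. A superscript $\A$ denotes an operator on $\A$ with zero data on the circle.

Two Dirichlet-to-Neumann operators act on the circle. The first, $N$, belongs to $\A$ with zero data on $\pa\Omega$. It is holomorphic for small $|\la|$ and $|\Im\al|$, and $N-\tilde N$ is smoothing. The second, $E$, belongs to the outside of the circle. It is diagonal in the basis $e^{i(n+\al)\theta}$, with entries $E_n=-\ka K'_{n+\al}(\ka)/K_{n+\al}(\ka)$. Put
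$$f=\det\big((N+E)(\tilde N+E)^{-1}\big),\qquad Z_\al(\la)=\Tr(G_\al^2-\tilde G_\al^2).$$
Imposing a Dirichlet condition on the circle lowers $G_\al$ by $P(N+E)^{-1}P^*$, where now $P^*P=\pa_\la(N+E)$. Therefore
\begin{equation}\label{KREIN}
Z_\al=-\pa_\la^2\log f+\Tr(G_\al^\A)^2-\Tr(\tilde G_\al^\A)^2 .
\end{equation}

\begin{lem}\label{AVG}
$\int_{-1/2}^{1/2}\log f\,d\al$ extends holomorphically in $\la$ to $\la=0$.
\end{lem}

\begin{proof}
Dilate both domains by $e^\sigma$, keep the circle fixed, and differentiate at $\sigma=0$. Let $C$ send data on the circle to the normal derivative on $\pa\Omega$ of the solution in $\A$. Hadamard's variational formula gives
$$\pa_\sigma N=C^*hC,\qquad \pa_\sigma\Tr(G^\A_\al)^2=\Tr h\,\pa^2_\la\Lambda^\A_\al.$$
Also $\Lambda_\al^{ex}=\Lambda_\al^\A-C(N+E)^{-1}C^*$. So \eqref{KREIN} gives $\pa_\sigma Z_\al=\Tr h\,\pa_\la^2\Lambda^{ex}_\al-\Tr\tilde h\,\pa_\la^2\tilde\Lambda^{ex}_\al$. The mean of this over $\al$ is $W^X-\tilde W^X=0$.

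On the other hand, the dilation replaces $Z=\int Z_\al\,d\al$ by $e^{4\sigma}Z(e^{2\sigma}\la)$. Hence $Z=c\la^{-2}$, and $\int\log f\,d\al-c\log\la$ is holomorphic at $0$. Since $N$ and $\tilde N$ are uniformly positive and $E\ge0$, $\log f$ stays bounded as $\la\downarrow0$. Thus $c=0$.
\end{proof}

\subsection{Low energy expansion}
Write $I_\nu(\ka\varrho)=\ka^\nu i_\nu(\la,\varrho)$. The function $i_\nu$ is entire in $(\nu,\la)$, equals $(\varrho/2)^\nu/\Gamma(1+\nu)$ at $\la=0$, and satisfies $i_{-n}=\la^ni_n$ for $n\in\Z$. With $\nu=n+\al$ and $\zeta=\ka^{2\al}$,
$$E_n=-\pa_\varrho\log(i_{-\nu}-\zeta\la^ni_\nu)\big|_{\varrho=1}.$$
We now treat $\zeta$ as an independent variable. Shifting $n$ gives
\begin{equation}\label{PER}
f(\al+1,\la,\la\zeta)=f(\al,\la,\zeta).
\end{equation}
To include $\al=0$ we use $Y=(1-\zeta)/\al$ as a coordinate, and put $Y^*=-Y/\zeta$.

\begin{lem}\label{FACT}
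Let $V$ be a closed rectangle in a thin strip about $\R$ containing no non-zero integer. For small $\delta$, on the set $\al\in V$, $|\la|<\delta^2$, $|\la Y|<\delta$, $|\la Y^*|<\delta$ we have
$$f=\frac{1-\zeta\,r(\al,\la)}{1-\zeta\,\tilde r(\al,\la)}\,e^{\Psi}.$$
Here $\Psi$ is bounded and holomorphic. The function $r$ is holomorphic, non-zero and real for real arguments, with $r(0,\la)=1$ and $r(-\al,\la)=1/r(\al,\la)$.
\end{lem}

\begin{proof}
We have $E_n=-\pa_\varrho k_n/k_n$, where
\begin{align*}
k_n&=\al^{-1}(i_{-\nu}-\la^ni_\nu)+\la^nYi_\nu&&(n\ge0),\\
k_n&=\al^{-1}(i_{\nu}-\la^{-n}i_{-\nu})+\la^{-n}Y^*i_{-\nu}&&(n<0).
\end{align*}
For $n\ne0$, $E_n$ is therefore holomorphic in $(\al,\la,\la Y,\la Y^*)$, and is uniformly within $O(\delta)$ of $(n+\al)\operatorname{sgn}n$.

Take $\la=0$. A harmonic function on $\A$ which obeys the conditions $E_n$, $n\neq0$, continues outside the circle as a series in $z^{\al-j}$ and $\bar z^{-\al-j}$, $j\ge0$. Let $w=z/c_0+O(1)$, $0<c_0<1$, be the exterior Riemann map. Re-expand the series in $w$. If the function vanishes on $\pa\Omega$, it must be a multiple of $(w^\al-\bar w^{-\al})/\al$, read as $2\log|w|$ at $\al=0$. The $n=0$ mode of this function does not vanish on the circle.

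It follows that the block $n\ne0$ of $N+E$, which has index zero, is invertible. The Schur complement of this block is $n_0+E_0$, where $n_0=\al\coth(\al\log c_0^{-1})$ at $\la=0$. Invertibility persists for small $\delta$.

So $f$ equals $d/\tilde d$ times a factor with bounded holomorphic logarithm, where $d=n_0k_0-\pa_\varrho k_0$. Now $d=d_0+d_1Y$, where $d_0,d_1$ are within $O(\delta)$ of their values at $\la=0$, and there $d_1=(n_0-\al)i_\al\neq0$. At $\la=0$ the zero of $d$ is given by
$$\zeta^{-1}=(c_0/2)^{2\al}\,\Gamma(1-\al)/\Gamma(1+\al).$$
By Rouch\'e's theorem $d$ has exactly one zero $Y_0(\al,\la)$, and $d/(Y-Y_0)$ is uniformly close to $d_1|_{\la=0}$. Put $r=(1-\al Y_0)^{-1}$. Its reality follows from self-adjointness. Complex conjugation of solutions replaces $(\al,\zeta)$ by $(-\al,1/\zeta)$, which gives the last identity.
\end{proof}

\begin{lem}\label{IND}
For real $\al\notin\Z$ and small $\la$, $\log f$ is independent of $\zeta$ and holomorphic in $\la$.
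\end{lem}

\begin{proof}
For $\al\notin\Z$, $\Psi$ is bounded on an annulus $C|\la|<|\zeta|<(C|\la|)^{-1}$. Its Laurent series is therefore $\Psi_0(\al,\la)+\Psi_++\Psi_-$, where
$$\Psi_\pm=\sum_{k\ge1}(\la\zeta^{\pm1})^k\psi_{\pm k}(\al,\la),\qquad \psi_{\pm k}\text{ holomorphic},\quad|\psi_{\pm k}|\le C^k.$$
Take logarithms in \eqref{PER} on $C<|\zeta|<(C|\la|)^{-1}$ and compare positive powers of $\zeta$:
$$\Psi_+(\al,\la,\zeta)=\log\frac{1-\la\zeta\,r(\al+1,\la)}{1-\la\zeta\,\tilde r(\al+1,\la)}+\Psi_+(\al+1,\la,\la\zeta).$$
There is a similar identity for $\Psi_-$. Suppose that $r-\tilde r=O(\la^p)$ near $\al=0$. By continuation this holds for all non-integral $\al$ in the strip. Iterating the two identities then gives $\psi_{\pm k}=O(\la^p)$. So it suffices to prove $r=\tilde r$.

Suppose instead that $r-\tilde r=\la^p(c\al^j+O(\al^{j+1}))+O(\la^{p+1}\al)$, with $c\ne0$, $p\ge0$ and $j\ge1$. Put $\zeta=\ka^{2\al}$ and let $\ka\downarrow0$. For $|\Re\al|\le\frac12$, both $\la Y$ and $\la Y^*$ are $O(\ka|\log\ka|)$. We may therefore compute $\int_{-1/2}^{1/2}\Psi\,d\al$ along a fixed path passing above $0$. On this path $\Psi_\pm=O(\ka^{2p+1})$, while $\Psi_0$ contributes a holomorphic function of $\la$. Lemma \ref{AVG} and the symmetry of $r$ now give
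$$\int_0^{1/2}\log\frac{1-\ka^{2\al}r}{1-\ka^{2\al}\tilde r}\,d\al=(\text{holomorphic in }\la)+O(\ka^{2p+1}).$$
But the substitution $x=2\al|\log\ka|$ shows that the left side is asymptotic to
$$-c\,\la^p\,|2\log\ka|^{-j-1}\int_0^\infty\frac{x^j\,dx}{e^x-1}.$$
No holomorphic function of $\la$ behaves in this way.
\end{proof}

\subsection{The monodromy operator}
Let $\Sigma\subset X$ be the outward normal ray at a point on or near an arc of the hull, and let $X_\Sigma$ be the part of $X$ ahead of it. For $g\in C_b(\Sigma)$, let $P_\Sigma g$ be the bounded solution of $(\Delta+\la)u=0$ in $X_\Sigma$ which equals $g$ on $\Sigma$ and $0$ on $\pa X$.

\begin{defn}
The monodromy operator is $Mg=(P_\Sigma g)\circ\tau|_\Sigma$. We denote by $\Pi_n(\ka)$ the product of the moduli of its $n$ largest eigenvalues.
\end{defn}

The kernel of $M$ is bounded and decays exponentially in both variables. So $M$ is compact, and the traces $\Tr M^j$, $j\ge2$, determine its non-zero eigenvalues.

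\begin{prop}\label{MON}
$\Pi_n(\ka)=\tilde\Pi_n(\ka)$ for all $n$ and all $\ka>0$.
\end{prop}

\begin{proof}
Fix a real $\al\notin\Z$. The function $Z_\al$ is holomorphic in $\Re\ka>0$. It continues across each $\ka\in i\R\setminus0$. To see this, adjust the radius of the circle so that $-\la$ is a Dirichlet eigenvalue of neither $\A$ nor $\tilde\A$. Then $N+E$ and $\tilde N+E$ are invertible by Rellich's uniqueness theorem, and \eqref{KREIN} applies.

By Lemma \ref{IND}, $Z_\al$ is holomorphic in $\la$ at $0$. Hence it is entire in $\la$. Krein's trace formula gives $Z_\al=\int\xi(x)(x+\la)^{-3}dx$, with $\xi$ supported in $[0,\infty)$. This has no jump across the real axis, so $\xi''=0$. Thus $\xi=0$ and $Z_\al=0$.

Let $G$ be the Green function of $X$ and $F$ a fundamental domain. Put $\Theta_j=\int_FG(\tau^jy,y)\,dy$ for $j\ge1$. The $j$th Fourier coefficient of $Z_\al$ in $\al$ is $-\pa_\la(\Theta_j-\tilde\Theta_j)$, and $\Theta_j\to0$ as $\la\to\infty$. So $\Theta_j=\tilde\Theta_j$.

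Let $G_j$ be the Green function of $\tau^jX_\Sigma$, extended by zero. Then $\pa_\la P_\Sigma=-G_0P_\Sigma$. On $\tau^jX_\Sigma$, the function $(G_0-G_j)(\cdot,y)$ is the Poisson extension of $G_0(\cdot,y)|_{\tau^j\Sigma}$. With $g(y)=G_0(\tau^jy,y)$, we get
$$-\pa_\la\Tr M^j=\int(G_0-G_j)(\tau^jy,y)\,dy=\int\big(g(y)-g(\tau^{-j}y)\big)dy=j\Theta_j.$$
The last step is telescoping, since $g(\tau^ky)\uparrow G(\tau^jy,y)$ as $k\to\infty$. Finally $\Tr M^j\to0$ as $\la\to\infty$, so $\Tr M^j=\Tr\tilde M^j$.
\end{proof}

\section{Creeping waves}

From now on $\ka\to+\infty$ and $\ep=\ka^{-1/3}$. The zeros of $\Ai(-a)$ are $a_1<a_2<\cdots$. In estimates, formal series are truncated at a high order. An error $O(\ka^{-\infty})$ is one which is $O(\ka^{-N})$ for any given $N$ if that order is high enough.

\subsection{Formal caustics}
Parametrize an arc of the hull, slightly prolonged along $\pa\Omega$, by its tangent angle, so that $\gamma'=R\,e(\ph)$. Let $s$ be arclength, $c=(R/2)^{1/3}$ and $H_0=\gamma\cdot e-s$. Then
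$$H_0'=\gamma\cdot e',\qquad H_0'''+H_0'=-R.$$
For a formal series $H=\sum H_u(\ph)I^u$, consider the phase $H(\ph,I)-\gamma(\ph_0)\cdot e(\ph)$. At $I=0$ it equals $-s(\ph_0)+\frac13c^3(\ph_0-\ph)^3+\cdots$. As in \cite{CFU}, a formal change of variable $w=c(\ph_0-\ph)+\cdots$ brings it to the form
$$\tfrac13w^3+\rho(\ph_0,I)\,w+\theta(\ph_0,I).$$

The coefficient of $I^u$ in $\rho$ is $-H_u'/c$ plus terms in $H_0,\dots,H_{u-1}$. So the condition $\rho=I$ determines $H$, up to adding a series in $I$ alone. We have $H_1'=-c$, and each $H_u'$, $u\geq1$, is a polynomial over $\Q$ in $c^{\pm1}$ and the derivatives of $c$. The lines $x\cdot e'(\ph)=\pa_\ph H$ envelop the formal caustics of \cite{La}, \cite{MM}.

Put $\eta=\sqrt{-I}$. The two critical values of the phase differ by $\frac43\eta^3$. Differentiating this fact in $\ph_0$ shows that the critical points have the form $\ph_0\pm\delta$, with $\delta=\eta/c+O(\eta^3)$. Thus
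\begin{equation}\label{EIK}
H(\ph_0+\delta,I)-H(\ph_0-\delta,I)-2H_0'(\ph_0)\sin\delta=\tfrac43\eta^3,
\end{equation}
and the left side is stationary in $\delta$.

Next let $b=\sum b_{ul}(\ph)I^u\ka^{-l}$. Integration by parts against $e^{\ka(w^3/3+Iw)}$ reduces $b\,d\ph$ to $(g_0+g_1w)\,dw$, with $g_0,g_1$ independent of $w$. The condition $g_1=0$ is a sequence of non-singular first order linear differential equations for the $b_{ul}$. We solve them with $b_{00}>0$.

\begin{defn}
The forward creeping waves are
$$U_j(x)=\frac1{2\pi i\ep}\int e^{\ka(H(\ph,I)-x\cdot e(\ph))}\,b\,d\ph,\qquad I=\ep^2a_j.$$
The contour is $\ph=\ph_*+i\sigma-C_0\sigma^2$, $|\sigma|\le\sigma_0$, with $C_0$ large, $\sigma_0$ small, and $\ph_*$ close to the tangent angle at the place considered. The backward waves $U_j^*$ are obtained by changing the signs of $\ka$ and $C_0$, with $I$ and the prefactor unchanged.
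\end{defn}

These are exact solutions of $(\Delta+\la)U=0$. Write $x=\gamma(\ph_0)+\ep^2c\,y\,\mathbf n$ with $y\ge0$, and put $t=-H_1(\ph_0)/\ep$. The integrand is exponentially small at the ends of the contour, so small changes of $\ph_*$ are negligible. Deform the middle of the contour to the Airy contour and put $\ph=\ph_0-\ep z/c$. Taylor expansion gives
\begin{equation}\label{AIRY}
e^{\ka s+a_jt}\,U_j\sim\sum_{k\ge0}\ep^k\big(p_k\Ai(y-a_j)+q_k\Ai'(y-a_j)\big).
\end{equation}
Here $p_k,q_k$ are polynomials in $(y,a_j)$ with coefficients depending on $\ph_0$, while $p_0=b_{00}/c$ and $q_0=0$. The remainders are $O(\ep^Ne^{-y})$, and the expansion may be differentiated. Since $\rho=I$ and $g_1=0$, the left side is $O(\ka^{-\infty})$ at $y=0$. The same statements hold for $e^{-\ka s-a_jt}U_j^*$.

Let $\Sigma_t$ be the normal ray with parameter $t$. Let $[u,v]_t=\int_{\Sigma_t}(u\,\pa v-v\,\pa u)$, where $\pa$ is the derivative along $e(\ph_0)$. The products of a polynomial with $\Ai^2$, $\Ai\Ai'$ or $\Ai'^2$ have primitives which are combinations of such products. So \eqref{AIRY} gives
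\begin{equation}\label{NORM}
\ep\,[U_j,U_j^*]_t\sim\Ai'(-a_j)^2\sum\ep^kn_k(a_j),
\end{equation}
with polynomials $n_k$ and a constant $n_0>0$.

\subsection{Propagation along an arc}
Fix $n$ and write $P_t=P_{\Sigma_t}$. For $i,j\le n$ define
$$Q_{t't}\,g=e^{\ka(s'-s)}P_tg|_{\Sigma_{t'}},\qquad v_i(t)=e^{\ka s+a_it}U_i|_{\Sigma_t},$$
$$l_j(t)g=\ep\,e^{-\ka s-a_jt}\,[P_tg,U_j^*]_{t+1}.$$
We use supremum norms.

\begin{lem}\label{STEP}
The $v_i$ and $l_j$ are uniformly bounded. Fix $T_0\ge1$. For large $\ka$, uniformly along the arc and for $T=t'-t\in[T_0,2T_0]$:

\noindent(a) $Q_{t't}v_i(t)=e^{-a_iT}v_i(t')$ and $l_j(t')Q_{t't}=e^{-a_jT}l_j(t)$, up to $O(\ka^{-\infty})$;

\noindent(b) $l_j(t)v_i(t)=\delta_{ij}\,\ep[U_i,U_i^*]_t+O(\ka^{-\infty})$;

\noindent(c) on $\bigcap_j\ker l_j(t)$, $\|Q_{t't}\|\le Ce^{-a_{n+1}T}$, with $C$ independent of $T_0$.
\end{lem}

\begin{proof}
The maximum principle gives
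\begin{equation}\label{PLANE}
|P_tg(x)|\le\|g\|\,e^{-\ka(x-\gamma(\ph_0))\cdot e(\ph_0)}.
\end{equation}
For bounded $T$ this implies $|Q_{t't}g|\le\|g\|e^{CT^3-Ty/2}$. By elliptic estimates at scale $\ka^{-1}$, a derivative costs a factor $O(\ka)$, up to $\pa X$. Together with \eqref{AIRY}, this proves boundedness.

(a) Consider $P_tv_i-e^{\ka s+a_it}U_i$ between $\Sigma_t$ and $\Sigma_{t'+2}$. It vanishes on $\Sigma_t$. On $\pa X$ it is $O(\ka^{-\infty})$ times the plane wave in \eqref{PLANE}. Dominate its values on $\Sigma_{t'+2}$ by a plane wave decaying backwards; up to $\Sigma_{t'+1}$ this has relative size $O(e^{-\ka\ep/C})$. The maximum principle gives the first relation. The second follows from Green's formula between $\Sigma_{t+1}$ and $\Sigma_{t'+1}$, since $U^*_j$ is negligible on $\pa X$.

(b) The case $i=j$ follows from the same comparison. For $i\ne j$, (a) shows that each step multiplies the bounded quantity $l_j(t)v_i(t)$ by $e^{(a_i-a_j)T}$, up to $O(\ka^{-\infty})$. Iterate over $(\log\ka)^2$ steps in the contracting direction.

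(c) Take sequences $\ka\to\infty$ and $g\in\bigcap\ker l_j$ with $\|g\|\le1$, and put $w(T,y)=Q_{t+T,t}\,g$. In these variables the equation is
$$w_T=w_{yy}-yw+\cdots,$$
where the omitted coefficients tend to zero locally uniformly with their derivatives. We show that the $w$ are equicontinuous on compact subsets of $T>0$, $y\ge0$.

Divide $P_tg$ by the plane wave in \eqref{PLANE}, and scale the tangential and normal Cartesian coordinates by $\ep$ and $\ep^2$. The quotient satisfies $2v_1=v_{22}+\ep^2v_{11}$. Caccioppoli's inequality bounds $v_2$ and $\ep v_1$ in $L^2_{loc}$, uniformly in $\ep$. A second application bounds $v_{22}$ and $\ep^2v_{11}$, hence $v_1$. Iteration gives uniform interior estimates. Near $y=0$, the barrier $\sqrt y+(T-T_1)^2$ gives $|w(T_1,y)|\le C\sqrt y$.

A subsequence therefore converges, uniformly in $y$, to a solution of $w_T=w_{yy}-yw$ with $w(T,0)=0$ and $|w|\le e^{CT^3-Ty/2}$. The Wronskian defining $l_j$ is independent of the ray up to $O(\ka^{-\infty})$. Average it over $1\le T\le2$ with a smooth weight and integrate by parts. In the limit, $l_jg=0$ says that $w$ is orthogonal to $\Ai(y-a_j)$. These are the Dirichlet eigenfunctions of $-\pa_y^2+y$. Hence $|w|\le Ce^{-a_{n+1}T}$ for $T\geq 1$, which implies (c).
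\end{proof}

\subsection{Crossing a lid}
Place a lid at $A=(0,0)$, $B=(\ell,0)$, so that $\Omega\subset\{x_2>0\}$. Normalize the phases of the two arcs by $H_A(0,I)=H_B(0,J)=0$. Thus $s(A)=0$, $s(B)=\ell$, and $t=0$ at both points. We have
$$H_A(\ph,I)-H_B(\ph,J)=\tfrac12\ell\ph^2-\big(c_A(0)I-c_B(0)J\big)\ph+\cdots.$$

\begin{defn}
Let $\ph_c(I,J)$ be the critical point of this series. The \emph{lid function} $L(I,J)$ is the critical value. Its mixed part is
$$L^\circ=L(I,J)-L(I,0)-L(0,J)=gIJ+\cdots,\qquad g=c_A(0)c_B(0)/\ell>0.$$
\end{defn}

A mirror reflection of $\Omega$ exchanges $A$ with $B$ and replaces $H(\ph,I)$ by $-H(-\ph,I)$. It therefore replaces $L(I,J)$ by $L(J,I)$.

\begin{lem}\label{LID}
Let $u=P_{\Sigma_A}(U_i^A|_{\Sigma_A})$. The Wronskian of $u$ and $U_j^{B*}$, taken just beyond $B$, has the expansion $C\ep^{-1/2}\K(a_i,a_j)$, where $C>0$ and
$$\K(a,a')=e^{\ka L(I,J)}\beta(I,J,\ka^{-1}),\qquad I=\ep^2a,\quad J=\ep^2a'.$$
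Here $\beta$ is a formal series with constant term $1$.
\end{lem}

\begin{proof}
Put $d=\ka^{-2/5}$ and work in the part of the exterior where $0\le x_1\le\ell$ and $x_2\le d$. By (iii) this region meets $\pa\Omega$ only within $O(\sqrt d)$ of $A$ and $B$.

Let $|\vartheta|\le d$. By \eqref{AIRY}, $Ce^{-\ka x\cdot e(\vartheta)}$ dominates $u$ on $\Sigma_A$, hence everywhere. For $U_i^A$, move the vertex of the contour to $\vartheta$, and note that $\max(x_2,0)=o(x_1)$ in our region. If $\vartheta$ has the sign of $x_2$, both functions are then bounded by
$$\ka^C\exp\big(-\ka x_1-\tfrac12\ka|\vartheta x_2|+C\ka\vartheta^2\big).$$
Take $|\vartheta|$ to be a small multiple of $d$. For $|x_2|\ge d/2$ the bound is $O(\ka^{-\infty})e^{-\ka x_1-|x_2|}$. The same estimates hold for $U_j^{B*}$, with $e^{\ka x_1}$ in place of $e^{-\ka x_1}$.

On the boundary beyond $A$ we have $s\ge x_1$ and $t\ge0$, so $U_i^A=O(\ka^{-\infty})e^{-\ka x_1}$ there. Likewise $U_j^{B*}=O(\ka^{-\infty})e^{\ka x_1}$ on the boundary before $B$. By Green's formula we may move the Wronskian to the segment $x_1=\ell/2$, $|x_2|\le d$. Apply the maximum principle in $x_1\le3\ell/4$, with the barriers $e^{\mp\ka x_1}$. It gives $u-U_i^A=O(\ka^{-\infty})e^{-\ka x_1}$ near this segment, so we may replace $u$ by $U_i^A$.

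On the segment, both contours can be deformed to a short piece of the imaginary axis and cut off smoothly, with exponentially small errors. The waves are then Fourier integrals in $x_2$, rapidly decreasing in $\ka^{1/2}x_2$. By Plancherel's theorem their Wronskian is a constant times
$$\ep^{-2}\int e^{\ka(H_A(\ph,I)-H_B(\ph,J))}\,b_A\,b_B^*\,d\ph.$$
Steepest descent at $\ph_c$ finishes the proof.
\end{proof}

\begin{prop}\label{ASY}
For each $n$ there is a complete asymptotic expansion
$$\Pi_n(\ka)\sim\prod_{i\le n}\mathbf e(a_i)\ \prod_{\rm lids}\det\big(\K(a_i,a_j)\big)_{i,j\le n},$$
$$\mathbf e(a)=C_1\,\ep^{m/2}\Ai'(-a)^{-2m}\,e^{-C_2\ka-C_3a/\ep}\,\hat e(a),\qquad \hat e=1+\sum_{k\ge1}\ep^ke_k(a).$$
The constants $C_i>0$ and the polynomials $e_k$ do not depend on $n$.
\end{prop}

\begin{proof}
$\Pi_n$ is the spectral radius of $\bigwedge^nM$, which we measure in the projective tensor norm. Factor $M$ into steps along the arcs, as in Lemma \ref{STEP}, and jumps across the lids. By \eqref{PLANE} a jump has norm at most $e^{-\ka\ell}$.

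Fix $T_0$ large. By Lemma \ref{STEP}, up to $O(\ka^{-\infty})$ the operator $e^{T\sum a_i}\bigwedge^nQ_{t't}$ is block diagonal. It sends $v_1\wedge\dots\wedge v_n$ at $t$ to the corresponding vector at $t'$. On the kernel of $l_1\wedge\dots\wedge l_n$ it has norm at most $\frac12$.

An arc has about $\ep^{-1}$ steps. Their product is therefore of rank one up to $O(\ka^{-\infty})$. Without the normalizing exponentials, it is
$$\big(U_1\wedge\dots\wedge U_n\big)\otimes\big([\,\cdot\,,U_1^*]\wedge\dots\wedge[\,\cdot\,,U_n^*]\big)\Big/\prod_i[U_i,U_i^*].$$
Compose these operators with the jumps and use \eqref{NORM} and Lemma \ref{LID}. The normalizations of $H$ at the two ends of an arc differ by a series in $I$. This supplies the exponential in $\mathbf e$, and the non-zero eigenvalue of the product is as stated.

Apart from that exponential, this eigenvalue has size $\ep^{mn^2/2}$ (see Lemma \ref{SCHUR}). So the errors change it only by a relative $O(\ka^{-\infty})$.
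\end{proof}

\section{Spectral invariance of the lid function}

\subsection{Independence of the Airy zeros}

\begin{lem}\label{AI}
Let $p_k(n)=\sum_{i\le n}a_i^k$. If a polynomial $P(n,p_1(n),\dots,p_q(n))$ vanishes for all large $n$, then $P=0$.
\end{lem}

\begin{proof}
Let $\theta(x)$ be the argument of $\operatorname{Bi}(-x)+i\Ai(-x)$. It is an analytic diffeomorphism of $\R$ onto $(0,\infty)$. Put $a(z)=\theta^{-1}(\pi z)$, so that $a(n)=a_n$. The standard Airy asymptotics give two facts. First, $a$ extends holomorphically to a right half-plane, where it is $O(|z|^{2/3})$. Second, $a(z)\sim-(\frac34|\log z|)^{2/3}$ as $z\downarrow0$. An unbounded algebraic germ grows like a power, so $a$ is transcendental over the germs meromorphic at $0$.

Each $p_k$ extends to the half-plane with polynomial growth, so that $p_k(z)-p_k(z-1)=a(z)^k$. Indeed, integrate the convergent series $-\sum_{j\ge1}(a^k)^{(k+2)}(z+j)$ a total of $k+2$ times and add a suitable polynomial. The difference equation continues $p_k$ analytically along $z>-1$. By Carlson's theorem, $P(z,p(z))=0$ there.

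Thus $P\big(z-1,(p_k(z)-a(z)^k)_k\big)=0$ for small $z>0$, and the $p_k$ are analytic at $0$. By transcendence we may replace $a(z)$ by a free variable $x_1$. The resulting identity continues to all $z>-1$. Repeating the argument $q$ times gives
$$P\big(z-q,\,(p_k(z)-x_1^k-\dots-x_q^k)_k\big)=0.$$
The first $q$ power sums of $q$ variables are algebraically independent, so $P=0$.
\end{proof}

\subsection{Dependence on the size of the determinant}
We absorb $e^{\ka L(I,0)}$ and $e^{\ka L(0,J)}$ into $\hat e$, and so replace $L$ by $L^\circ$ in $\K$. Put $x=\ep^{1/2}a$ and $\hbar=\ep^{3/2}$. Then
$$\K=e^{gxx'}\Big(1+\sum_{k\ge1}\hbar^kQ_k(x,x')\Big)$$
with polynomials $Q_k$. The next lemma is a perturbation of the character expansion in \cite{IZ}. We write $s_\mu$ for Schur polynomials.

\begin{lem}\label{SCHUR}
For free variables $x_1,\dots,x_n$,
$$\det\K=\frac{g^{n(n-1)/2}}{\prod_{r<n}r!}\prod_{i<j}(x_i-x_j)^2\,F_n,\qquad F_n=\sum_{\mu,\mu',k}\hbar^kc_{\mu\mu'k}(n)\,s_\mu(x)s_{\mu'}(x),$$
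and $F_n$ has constant term $1$. For all integers $n$ not less than the lengths of $\mu$ and $\mu'$, the coefficient $c_{\mu\mu'k}(n)$ is the value of one rational function, regular at these integers.
\end{lem}

\begin{proof}
Write the coefficient of $x^rx'^{r'}$ in $\K$ as $\frac{g^r}{r!}(1+B)_{rr'}$. A term $\hbar^kx^ux'^v$ contributes $\hbar^kg^{-u}r(r-1)\cdots(r-u+1)$ to $B_{r,r-u+v}$. So modulo any power of $\hbar$, $B$ is a band matrix which is polynomial in $r$ along each diagonal.

Apply the Cauchy--Binet formula. The coefficient of $s_\mu s_{\mu'}$ is $\prod_{(i,j)\in\mu}(n+j-i)^{-1}$ times the minor of $1+B$ with rows $\mu_i+n-i$ and columns $\mu'_i+n-i$, times $g^{|\mu|}$. Let $l$ be the larger of the two lengths. It remains to show that this minor is polynomial in $n\ge l$, modulo any power of $\hbar$.

Extend $B$ to negative indices by the same polynomials. Then $B_{rr'}=0$ for $r\ge0>r'$. Adjoining the indices $-q,\dots,-1$ to both rows and columns therefore multiplies the minor by a unit independent of $n$. Take $q$ large. The enlarged matrix contains the principal block on the interval $[-q,n-l-1]$.

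Compute the determinant of this block as $\exp\Tr\log$. Only finitely many powers of the block of $B$ matter. Their diagonal entries are given by one polynomial in $r$, except within a bounded distance of the ends. Near the lower end they are independent of $n$, and near the upper end they are polynomial in $n$. So this determinant is polynomial in $n$. By the Neumann series, so are the entries of the $l\times l$ Schur complement.
\end{proof}

\subsection{Separating the lids}

\begin{prop}\label{INV}
Choose a lid of $\Omega$ with the least value of $g$. After a mirror reflection if necessary, $\tilde\Omega$ has a lid with $\tilde L^\circ=L^\circ$.
\end{prop}

\begin{proof}
Combine Propositions \ref{MON} and \ref{ASY}. The leading terms for $n=1,2$ show that $m$, the $C_i$ and $\prod g$ agree for the two domains. Hence the series
$$\prod_{i\le n}\hat e(a_i)\prod_{\rm lids}F_n$$
agree at the Airy zeros, for every $n$.

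By Lemma \ref{SCHUR}, the coefficient of each power of $\ep$ is a polynomial in the $p_k(n)$, with coefficients rational in $n$. By Lemma \ref{AI}, the equality holds with $n$ and the $p_k$ as independent variables.

Fix $n_0\in\{1,3\}$. First substitute for the $p_k$ the power sums of $n_0$ free variables. This removes all partitions of length $>n_0$. The remaining coefficients are regular at $n_0$, so we may then put $n=n_0$. Dividing the identity for $n_0=3$ by those for $n_0=1$, we find that
\begin{equation}\label{THREE}
\prod_{\rm lids}\ \sum_{\sigma\in S_3}\operatorname{sgn}(\sigma)\,e^{\ka\Phi_\sigma}\beta_\sigma,\qquad \Phi_\sigma=\sum_{i=1}^3\big(L^\circ(I_i,I_{\sigma i})-L^\circ(I_i,I_i)\big),
\end{equation}
is the same for both domains. Here $I_i=\hbar x_i$, and $\beta_\sigma$ is a series in $I_1,I_2,I_3,\ka^{-1}$ with constant term $1$.

Exponentials $e^{\ka\Phi_j}$, with distinct $\Phi_j=O(|I|^2)$, are linearly independent over $\C[[I]]((\ka^{-1}))$ inside the integral domain $\C[[x]]((\hbar))$. Indeed, take a shortest relation $\sum A_je^{\ka\Phi_j}=0$, apply $\pa=\pa_{I_i}$, and eliminate the first term. Minimality gives
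$$A_1\pa A_2-A_2\pa A_1+\ka A_1A_2\,\pa(\Phi_2-\Phi_1)=0.$$
The highest power of $\ka$ forces $\Phi_1=\Phi_2$.

Expand \eqref{THREE}. For every series $\Phi$, the signed number of ways to write $\Phi$ as a sum of one $\Phi_\sigma$ from each lid is then the same for both domains. The quadratic part of $\Phi_\sigma$ is $-g(I_i-I_j)^2$ for a transposition, and $-\frac g2\sum_{i<j}(I_i-I_j)^2$ for a $3$-cycle. The three squares are linearly independent.

Take a lid whose $g$ is least among the lids of both domains, and let $\Phi=\Phi_{(123)}$ for this lid. Every representation of $\Phi$ consists of one $3$-cycle and identities, and so has sign $+1$. Hence the other domain has a lid for which $\Phi_{(123)}$ or $\Phi_{(132)}$ equals $\Phi$. In particular the two least values of $g$ agree. Applying $\pa_{I_1}\pa_{I_2}$ shows that $L^\circ(I,J)$ equals $\tilde L^\circ(I,J)$ or $\tilde L^\circ(J,I)$.
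\end{proof}

\section{The lid function and the boundary}

The rest of the argument is formal. A \emph{datum} is a triple $z=(\ell,c_A,c_B)$, with $\ell\in\C$, $c_A,c_B\in\C[[\ph]]$ and $\ell c_A(0)c_B(0)\ne0$. The coefficients of $L^\circ(z)$ are rational functions over $\Q$ of those of $z$. If the data of two domains share $c_A$ or $c_B$, then the domains are congruent by analytic continuation.

\subsection{Variation of the lid function}
Give $\ph,\eta,J$ weight $1$ and $I$ weight $2$. Varying $R$ in \eqref{EIK} gives
\begin{equation}\label{LIN}
\dot H(\ph_0+\delta,I)-\dot H(\ph_0-\delta,I)=2q(\ph_0)\sin\delta,\qquad q=\dot H_0',\quad q''+q=-\dot R.
\end{equation}
Suppose that $\dot R$ vanishes to order exactly $N$ and the point $\gamma(0)$ is fixed. Then $q$ has order $N+2$. Taking lowest weights in \eqref{LIN}, we see that $\dot H$ begins in weight $N+3$. Up to a power of $I$, its leading part is a non-zero multiple of
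\begin{equation}\label{EDGE}
\sum_ub_u\big(-I/c(0)^2\big)^u\,\pa_\ph^{2u}\ph^{N+3},\qquad\text{where }\ \frac x{\sinh x}=\sum b_ux^{2u}.
\end{equation}
For $u\ge1$ we have $b_u=2\sum_{l\ge1}(-1)^{l-1}(-\pi^2l^2)^{-u}\neq0$.

\begin{lem}\label{VAR}
Suppose two data have the same $\ell$, and their radii $R_A$, $R_B$ first differ at orders $N_A,N_B\ge1$. Then the difference of their lid functions is $P_A-P_B$, where:

\noindent(a) $P_A$ contains only monomials $I^uJ^v$ with $2u+v\ge N_A+3$, and it contains all those with $2u+v=N_A+3$ and $v\ge1$;

\noindent(b) $P_B$ contains only monomials with $u+2v\ge N_B+3$, and it contains all those with $u+2v=N_B+3$ and $u\ge1$.
\end{lem}

\begin{proof}
Along the segment joining the two data, $\dot L=\dot H_A(\ph_c,I)-\dot H_B(\ph_c,J)$. Let $P_A,P_B$ be the integrals of the two terms. The part of $\ph_c$ of weight one is $-c_B(0)J/\ell$, so (a) follows from \eqref{EDGE}. Exchanging the roles of $I$ and $J$ gives (b).
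\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{FIVE}}
By Proposition \ref{INV} we can mark oriented lids so that all members of the set have the same $L^\circ$. Suppose that two non-congruent members have the same five numbers. Since they have the same $g$, they also have the same $R_B(0)$. So $2\le N_A,N_B<\infty$ and $N_A\ne3$.

The mixed parts of $P_A$ and $P_B$ coincide. If $N_A$ is even, $P_A$ contains $I^{N_A/2+1}J$, so $N_B\le N_A/2$. If $N_A$ is odd, $P_A$ contains $I^{(N_A+1)/2}J^2$, so $N_B\le(N_A+3)/2$. The same inequalities hold with $A$ and $B$ exchanged. Hence $N_A,N_B\le3$. This leaves $N_A=2$, and then $N_B\le1$, a contradiction.

In a continuous family the lids vary continuously, and having a prescribed $L^\circ$ is a closed condition. By Baire's theorem, the marked lid can be chosen continuously on some ball of parameters. That ball injects continuously into $\R^5$, so it has dimension at most five. \qed

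\subsection{Finite determinacy of exceptional pairs}
Call a pair of data $(z,\tilde z)$ a \emph{solution} if $L^\circ(z)=L^\circ(\tilde z)$.

\begin{prop}\label{JET}
Let $(z,\tilde z)$ be a solution coming from two non-congruent domains. For some $N$, it is the only complex solution with its $N$-jet.
\end{prop}

\begin{proof}
Suppose not. Then for infinitely many $N$ there is a second solution which first differs from $(z,\tilde z)$ at order $N$. By symmetry we may assume that this difference occurs in $c_A$ or $\tilde c_A$ for infinitely many $N$. We shall deduce that $R_A=\tilde R_A$.

\emph{Step 1: common coordinates.} Put $\xi=-\pa_IH_A(\ph,I)$. At $\ph=\ph_c$ this equals $-\pa_IL$. Since $L^\circ=\tilde L^\circ$, we can add a series in $I$ to $\tilde H_A$ so that $\tilde\xi=\xi$ as functions of $(I,J)$. The part of $\xi$ of weight one is $-gJ$, so $(\xi,I)$ are coordinates of weights $(1,2)$.

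Differentiating \eqref{EIK} in $I$ gives $\xi(\ph_0\pm\delta,I)=\xi_0\pm\eta$ for some $\xi_0$. We use $(\xi_0,\eta)$ to parametrize both $(\ph_0,\delta)$ and $(\tilde\ph_0,\tilde\delta)$. To leading order, $(\ph_0,\delta)=(\xi_0,\eta)/c_A(0)$.

Let dots denote the linearization at $(z,\tilde z)$ in the direction of the second solution. Put $P=\dot H_A(\ph_c,I)-\dot{\tilde H}_A(\tilde\ph_c,I)$, regarded as a series in $(\xi,I)$. By \eqref{LIN},
\begin{equation}\label{COH}
P(\xi_0+\eta,I)-P(\xi_0-\eta,I)=2q(\ph_0)\sin\delta-2\tilde q(\tilde\ph_0)\sin\tilde\delta.
\end{equation}
Both $q$ and $\tilde q$ have order at least $N+2$, and one has order exactly $N+2$.

\emph{Step 2: for fixed $j$ and large $N$, \eqref{COH} has no terms of weight $\le N+3+j$.} Suppose that its lowest weight is $d\le N+3+j$. Since $q$ and $\tilde q$ vanish to order $N+2$, the part of weight $d$ has degree at most $2j+1$ in $\eta$. It is odd in $\eta$, so it has the form
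$$2\sum_{k=0}^jr_k\,\eta^{2k+1}\frac{\xi_0^{d-2k-1}}{(d-2k-1)!}.$$
Modulo functions of $I$, the series $P$ then begins with
\begin{equation}\label{LEAD}
\sum_u\Big(\sum_{k=0}^jr_kb_{u-k}\Big)(-I)^u\frac{\xi^{d-2u}}{(d-2u)!}.
\end{equation}

Apply Lemma \ref{VAR} to the change in $z$ and to the change in $\tilde z$. Both pairs are solutions, so $P_A-\tilde P_A$ and $P_B-\tilde P_B$ have the same mixed part. Its monomials satisfy $u+2v\ge N+3$. Along the segments, $\ph_c$ changes only in weight $>N/2$ and $\dot H_A$ only in weight $>2N$. So for large $N$, $P$ agrees with $P_A-\tilde P_A$ through weight $d$.

It follows that \eqref{LEAD} has no terms with $1\le d-2u\le2j+2$. Thus $\sum_kr_kb_{u-k}=0$ for $j+1$ consecutive large values of $u$. By the series for $b_u$ and the Cauchy--Binet formula, the determinant of this system is asymptotic to a non-zero constant times $\prod_{l\le j+1}(-\pi^2l^2)^{-u}$. So all $r_k$ vanish, a contradiction.

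\emph{Step 3: the germs coincide.} Extend the weight to quotients of series, and let $O_j$ denote a term of weight $>j$. Step 2 says that
$$q(\ph_0)\sin\delta=\tilde q(\tilde\ph_0)\sin\tilde\delta\,(1+O_j).$$
In particular $q$ and $\tilde q$ both have order $N+2$. Divide two such identities, with orders $N_1<N_2$, and extract a root of order $N_2-N_1$. We get $f(\ph_0)=\tilde f(\tilde\ph_0)(1+O_j)$ for formal diffeomorphisms $f,\tilde f$.

Hence $\tilde\ph_0$ is a function of $\ph_0$ modulo $O_j$, and then so is $\sin\tilde\delta/\sin\delta$. These two series do not depend on $j$. Therefore
$$\tilde\ph_0=F(\ph_0),\qquad \sin\tilde\delta=G(\ph_0)\sin\delta,\qquad F(0)=0,\quad G(0)=c_A(0)/\tilde c_A(0)>0.$$

Let $p=\pa_\ph H_A$, so that $d\xi\wedge dI=dp\wedge d\ph$. At $\ph=\ph_0+\delta$ we have $p=\gamma(\ph_0)\cdot e'(\ph)$. Hence
$$d\xi\wedge dI=-R_A(\ph_0)\sin\delta\,d\ph_0\wedge d\delta,$$
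and the same holds with tildes. Comparing, we see that $\pa\tilde\delta/\pa\delta$ depends only on $\ph_0$. So $\tilde\delta=G\delta$ and $\sin G\delta=G\sin\delta$, which forces $G=1$. Thus $\tilde\delta=\delta$ and $\tilde R_A(F)F'=R_A$.

Finally, let $(\ph_1,\delta_1)$ correspond to $(\xi_0+2\eta,\eta)$. Then $\ph_1-\ph_0=\delta+\delta_1$, and likewise $F(\ph_1)-F(\ph_0)=\delta+\delta_1$. The terms linear in $\eta$ give $F'=1$. Hence $\tilde R_A=R_A$, and the domains are congruent, contrary to assumption.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{DET}}
Let $\Omega,\tilde\Omega\in\D$ be isospectral and non-congruent. Proposition \ref{INV} gives a solution $(z,\tilde z)$, and Proposition \ref{JET} gives an integer $N$. Let $v$ be the $N$-jet of the solution and $V$ its Zariski closure over $\Q$.

Field automorphisms of $\C$ carry solutions to solutions. Those which fix $v$ must therefore fix every coefficient of $z$. So the coefficients of $c_A$ have the form $\rho_k(v)$, with $\rho_k\in\Q(V)$.

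Suppose that another pair of domains yields the same $N$ and $V$. Its jet is also a generic point of $V$, so some automorphism of $\C$ carries one jet to the other. By Proposition \ref{JET} it carries one solution to the other, and the two sequences $(\rho_k)$ coincide. Thus $\Omega$ lies in a finite-dimensional family which depends only on $(N,V)$. There are countably many such pairs $(N,V)$. \qed

\begin{thebibliography}{HHHH}

\bibitem[BB]{BB} V. M. Babich and V. S. Buldyrev, \emph{Short-Wavelength Diffraction Theory}, Springer (1991).

\bibitem[BLR]{BLR} C. Bardos, G. Lebeau and J. Rauch, Scattering frequencies and Gevrey 3 singularities, Invent. Math. 90 (1987), 77--114.

\bibitem[BH]{BH} M. V. Berry and C. J. Howls, High orders of the Weyl expansion for quantum billiards: resurgence of periodic orbits, and the Stokes phenomenon, Proc. Roy. Soc. London A 447 (1994), 527--555.

\bibitem[CFU]{CFU} C. Chester, B. Friedman and F. Ursell, An extension of the method of steepest descents, Proc. Cambridge Philos. Soc. 53 (1957), 599--611.

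\bibitem[CV]{CV} Y. Colin de Verdi\`ere, Sur les longueurs des trajectoires p\'eriodiques d'un billard, in \emph{G\'eom\'etrie symplectique et de contact}, Hermann (1984), 122--139.

\bibitem[DKW]{DKW} J. De Simoi, V. Kaloshin and Q. Wei, Dynamical spectral rigidity among $\Z_2$-symmetric strictly convex domains close to a circle, Ann. of Math. 186 (2017), 277--314.

\bibitem[EP]{EP} J.-P. Eckmann and C.-A. Pillet, Spectral duality for planar billiards, Comm. Math. Phys. 170 (1995), 283--313.

\bibitem[F]{F} F. G. Friedlander, \emph{Sound Pulses}, Cambridge Univ. Press (1958).

\bibitem[GWW]{GWW} C. Gordon, D. Webb and S. Wolpert, Isospectral plane domains and surfaces via Riemannian orbifolds, Invent. Math. 110 (1992), 1--22.

\bibitem[HZ.1]{HZ.1} H. Hezari and S. Zelditch, One can hear the shape of ellipses of small eccentricity, Ann. of Math. 196 (2022), 1083--1134.

\bibitem[HZ.2]{HZ.2} H. Hezari and S. Zelditch, Centrally symmetric analytic plane domains are spectrally determined in this class, arXiv:2104.08534.

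\bibitem[IZ]{IZ} C. Itzykson and J.-B. Zuber, The planar approximation II, J. Math. Phys. 21 (1980), 411--421.

\bibitem[La]{La} V. F. Lazutkin, The existence of caustics for a billiard problem in a convex domain, Math. USSR Izv. 7 (1973), 185--214.

\bibitem[Lu]{Lu} D. Ludwig, Uniform asymptotic expansion of the field scattered by a convex object at high frequencies, Comm. Pure Appl. Math. 20 (1967), 103--138.

\bibitem[MM]{MM} S. Marvizi and R. Melrose, Spectral invariants of convex planar regions, J. Differential Geom. 17 (1982), 475--502.

\bibitem[OPS]{OPS} B. Osgood, R. Phillips and P. Sarnak, Moduli space, heights and isospectral sets of plane domains, Ann. of Math. 129 (1989), 293--362.

\bibitem[S]{S} J. Sj\"ostrand, Propagation of analytic singularities for second order Dirichlet problems, Comm. Partial Differential Equations 5 (1980), 41--94.

\bibitem[Z.1]{Z.1} S. Zelditch, Spectral determination of analytic bi-axisymmetric plane domains, Geom. Funct. Anal. 10 (2000), 628--677.

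\bibitem[Z.2]{Z.2} S. Zelditch, Inverse spectral problem for analytic domains II: $\Z_2$-symmetric domains, Ann. of Math. 170 (2009), 205--269.

\bibitem[Zh]{Zh} J. Zhou, Boundary analyticity and the Dirichlet spectrum of strictly convex plane domains, arXiv:2612.42616.

\end{thebibliography}
\end{document}
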